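\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TV}{\mathrm{TV}}
\title{Polynomial Mixing from Typical Starts\\ for the Diluted $p$-Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider single-spin Glauber dynamics for the $p$-spin glass with $p\ge3$ on sparse Erd\H{o}s--R\'enyi and random regular hypergraphs. Whenever the limiting hypertree has nonreconstruction, we prove a weak Poincar\'e inequality with a polynomial constant. We deduce polynomial mixing from every initial state outside a set of polynomially small Gibbs measure. This covers all temperatures above the predicted dynamical glass transition, for every fixed degree and arity. The proof represents the Gibbs measure, up to a small error, as a function of independent variables, each of which typically affects only $O(\log n)$ spins. This function inserts the edges in a bounded number of batches. Local switches with a doubly exponentially small failure probability detach a neighborhood of each batch from the rest of the system, and linear algebra over $\mathbb F_2$ then corrects the new edges exactly.
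\end{abstract}

\section{Introduction}
The diluted $p$-spin glass, or random XORSAT at positive temperature, is a basic finite-connectivity model of a glass. Its Glauber dynamics is predicted to slow down at a temperature $T_{\mathrm d}$ where the free energy has no singularity. The cavity method identifies $T_{\mathrm d}$ with the reconstruction threshold on a hypertree~\cite{MM06,MS06}, and the chain is expected to be fast at every higher temperature. Nonreconstruction, however, is a statement about one spin under a typical boundary condition, while mixing in total variation concerns every function of the configuration.

Montanari and Semerjian~\cite{MS06} studied this prediction on random $d$-regular hypergraphs. They proved that single-spin correlation times are bounded when $d(p-1)\tanh(1/T)<1$, and exponentially large in a range of low temperatures. For $p=d=3$ these ranges are approximately $T>5.94$ and $T<0.470$, while $T_{\mathrm d}\approx0.510$. They also pointed out that rare metastable states close the spectral gap already above $T_{\mathrm d}$. The question is therefore one about typical initial states. Recent simulations support the prediction~\cite{Aug26}, but to our knowledge no polynomial mixing bound reaching $T_{\mathrm d}$ was known.

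Efthymiou~\cite{Eft22} sampled this model at high temperature by inserting edges one at a time. Algorithms based on edge insertion or annealing now reach the reconstruction regime for colorings, independent sets, random $k$-SAT, and spin systems on random regular graphs~\cite{GZ26a,GZ26b,GSZ26,Inc26,Ann26}. These algorithms change the target measure as they run. Jordan, Nguyen, and Zhou~\cite{JNZ26} reached $T_{\mathrm d}$ for sparse linear constraints with a quantum algorithm, and noted that they knew of no matching classical theorem. Our result concerns the ordinary chain on a fixed instance at a fixed temperature.

\subsection{Main results}
Fix $p\ge3$, and draw a hypergraph $H=([n],E)$ from one of two ensembles. In the \emph{Erd\H{o}s--R\'enyi ensemble}, $d>0$ is fixed and each $p$-subset of $[n]$ is an edge independently with probability $d/\binom{n-1}{p-1}$. In the \emph{regular ensemble}, $d\ge2$ is a fixed integer, $p$ divides $dn$, and $H$ is uniform among simple $d$-regular $p$-uniform hypergraphs. Give the edges independent uniform signs $J_a$. The Gibbs measure at inverse temperature $\beta>0$ is
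\[
 \mu(x)\propto\exp\Bigl(\beta\sum_{a\in E}J_ax_a\Bigr),
 \qquad x_a=\prod_{v\in a}x_v,\qquad x\in\{\pm1\}^n.
\]
Glauber dynamics picks a uniform vertex and resamples its spin conditional on the others. Write $P$ for its transition matrix, and put
\[
 \mathcal D(f)=\sum_v\mu[\Var_v(f)],
\]
where $\Var_v$ is the variance conditional on all spins except $x_v$. For vector-valued $f$, variances are summed over coordinates.

In the limiting hypertree, each vertex has $\mathrm{Poisson}(d)$ child edges in the first ensemble and $d-1$ in the second. Each child edge contains $p-1$ new vertices. Give its edges uniform signs, and draw $X$ from the free-boundary Gibbs measure. Let $M_r$ be the conditional mean of the root spin given the hypertree, the signs, and the spins at depth $r$, and put $m_r=\E|M_r|$. \emph{Nonreconstruction} means that $m_r\to0$. It holds for all $\beta$ below a threshold in $(0,\infty]$, and this threshold is what is meant by $1/T_{\mathrm d}$.

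\begin{theorem}\label{thm:main}
Fix $p\ge3$, $d$, and $\beta$ in either ensemble, and assume nonreconstruction. For every $A>0$ there is $C=C(p,d,\beta,A)$ such that the following statements hold with probability $1-o(1)$ over $(H,J)$. Every function $f$ from $\{\pm1\}^n$ to the unit ball of a Euclidean space satisfies
\begin{equation}\label{eq:wpi}
 \Var_\mu(f)\le n^C\mathcal D(f)+n^{-A}.
\end{equation}
Moreover, there is a set $\Omega_*$ with $\mu(\Omega_*)\ge1-n^{-A}$ such that
\begin{equation}\label{eq:mix}
 \max_{x\in\Omega_*}\|P^t(x,\cdot)-\mu\|_{\TV}\le n^{-A}
 \qquad\text{for all }t\ge n^C.
\end{equation}
\end{theorem}

Neither the degree nor the arity is assumed to be large. Applied to indicators, \eqref{eq:wpi} shows that every set with Gibbs measure between $4n^{-A}$ and $1/2$ has inverse-polynomial conductance. The proof also gives a classical polynomial-time sampler that produces a suitable initial state. We do not prove the complementary prediction that the chain is exponentially slow at every temperature below $T_{\mathrm d}$.

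\subsection{Proof overview}
We construct a map from $n$ independent variables to an approximate sample of $\mu$. Outside a rare set of inputs, changing one variable changes the output only on a connected set of size $O(\log n)$. The Efron--Stein inequality for the input then becomes \eqref{eq:wpi}.

The map starts from uniform spins and inserts the edges in a bounded number of sparse batches. For each new edge $a$ we seek a measure-preserving flip that reverses $x_a$ and preserves the products on the other new edges. Inside a small core, linear algebra gives a flip that preserves the product on every other core edge. This flip disturbs the edges leaving the core. We repair each of them with a \emph{switch}, a measure-preserving rearrangement of a bounded-depth subtree that flips its root. A switch of depth $r$ fails with probability $O(m_r)$, and its subtree is then absorbed into the core. For $p\ge3$, nonreconstruction forces $m_r$ to decay doubly exponentially. This outweighs the volume of the subtree, so the cores stay small. The same construction compares the planted and uniform sign distributions, and no separate estimate of the partition function is needed.

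Insertion of edges with local repairs goes back to Efthymiou; see~\cite{Eft22}. On trees, nonreconstruction was converted into rapid mixing by Martinelli, Sinclair, and Weitz~\cite{MSW04} and by Sly and Zhang~\cite{SZ17}. The latter paper and Wang~\cite{Wang26} use local modifications that free a spin with doubly exponentially small failure probability. Wang prepares them once along an interface so that they accommodate arbitrary interior changes, and our switches serve the same purpose. At zero temperature, sparse flips connecting XORSAT solutions were constructed in~\cite{AM15,IKKM15}. Transferring a Poincar\'e inequality through a Lipschitz map is classical, and weak Poincar\'e inequalities were developed for dense spin glasses in~\cite{HMRW25,DHMR26,HLY26}. Our last step uses the entropy dissipation bound underlying~\cite{LMRRW24}.

\section{Preliminaries}
Throughout, $n$ is sufficiently large. For $D\subseteq[n]$, let $x^D$ be obtained from $x$ by flipping the spins in $D$. The \emph{value} of an edge is $s_a(x)=J_ax_a$. Put $\theta=\tanh\beta$ and $w(\pm1)=(1\pm\theta)/2$. For a vector of values, $w$ denotes the product of these weights. For $E'\subseteq E$, the Gibbs measure of $E'$ is
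\[
 \mu_{E'}(x)=\frac{2^{-n}}{Z(E')}\prod_{a\in E'}(1+\theta s_a(x)),
\]
where $Z(E')$ is the normalizing constant. Under the \emph{planted law} on $E'$, the configuration $X$ is uniform, the values $s_a$ are independent of $X$ and of each other with law $w$, and $J_a=X_as_a$. The planted signs have density $Z(E')$ with respect to uniform signs, and given these signs $X$ has law $\mu_{E'}$. On a hypertree $Z\equiv1$, so the planted law is the law used to define $M_r$.

A subhypergraph $\Gamma$ is a set of edges together with the set $V(\Gamma)$ of vertices they cover. A single vertex also counts as a connected subhypergraph. We write $|\Gamma|$ for the number of edges, and say that two objects \emph{meet} if they share a vertex. Put
\[
 \chi(\Gamma)=|V(\Gamma)|-(p-1)|\Gamma|.
\]
For connected $\Gamma$, the \emph{excess} $\ex(\Gamma)=1-\chi(\Gamma)$ is the cycle rank of its incidence graph. It vanishes exactly for hypertrees. The excesses of disjoint connected subhypergraphs of $\Gamma$ sum to at most $\ex(\Gamma)$.

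\begin{lemma}\label{lem:geometry}
There is an integer $C_1=C_1(p,d)$ such that the following event $\mathcal G$ has probability $1-o(1)$. For every integer $\ell\in[\log n,\log^2n]$:
\begin{enumerate}
\item[(a)] $H$ has at most $e^{C_1\ell}$ connected subhypergraphs with at most $\ell$ edges;
\item[(b)] each of them meets at most $C_1\ell$ edges of $H$;
\item[(c)] each of them has excess at most $C_1\ell/\log n$;
\item[(d)] any $\ell$ or fewer edges of $H$ are linearly independent in $\mathbb F_2^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any prescribed $\ell\le2\log^2n$ edges are present with probability at most $(Cn^{1-p})^\ell$, where $C=C(p,d)$. This is immediate in the Erd\H{o}s--R\'enyi ensemble. In the configuration model the probability is at most $d^{p\ell}\prod_{i<\ell}\binom{dn-pi-1}{p-1}^{-1}$, and that model is simple with probability bounded away from zero~\cite{CFMR96}.

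A connected hypergraph with $\ell\ge1$ edges and excess $k$ is obtained from a hypertree with $\ell$ edges by identifying $k$ vertices with other vertices. There are at most $4^{p\ell}$ shapes of hypertree, $(p\ell)^{2k}$ identifications, and $n^{(p-1)\ell+1-k}$ labelings. The expected number of such subhypergraphs of $H$ is therefore at most
\begin{equation}\label{eq:first-moment}
 nC_0^\ell\,(p^2\ell^2/n)^k,\qquad C_0=C_0(p,d).
\end{equation}
Summation and Markov's inequality give (c). They also give (a) with a constant $C'$, for all $\ell\in[\log n,2\log^2n]$. Suppose a subhypergraph in (a) meets $m\ge2\ell$ edges. Adding $\ell$ of them produces at least $\binom{m-\ell}{\ell}\ge(m/\ell-1)^\ell$ connected subhypergraphs with at most $2\ell$ edges. Hence $m\le(1+e^{2C'})\ell$, which proves (b).

A minimal dependent set of $\ell$ edges is connected and covers each of its vertices at least twice. Its excess is at least $(p/2-1)\ell+1\ge\ell/2+1$. By \eqref{eq:first-moment}, the expected number of such sets is at most $\sum_{1\le\ell\le\log^2n}2p^2\ell^2(C_0p\ell/\sqrt n)^\ell=o(1)$.
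\end{proof}

\section{Local resampling}\label{sec:local}

\subsection{Spin switches}
Let $T$ be a finite hypertree with root $u$ and depth at most $r$, where $r\ge1$. Let $I$ be its set of vertices of depth less than $r$. Under the planted law on $T$, put
\[
 m(T)=\E\bigl|\E[X_u\mid J,X_{V(T)\setminus I}]\bigr|.
\]
Thus $m_r$ is the mean of $m(T)$ over the first $r$ generations of the limiting hypertree. Deleting a branch only removes observations. By Jensen's inequality, $m(T)$ is therefore nondecreasing under inclusion of rooted hypertrees.

\begin{lemma}\label{lem:decay}
Under nonreconstruction, $m_r\le C\exp(-c2^r)$ for some $c,C>0$.
\end{lemma}
\begin{proof}
The tree recursion at the root $u$ is
\[
 M_{r+1}=\tanh\sum_{a\ni u}\artanh\Bigl(\theta J_a\prod_{y\in a\setminus\{u\}}M_r^y\Bigr),
\]
where $M_r^y$ is computed in the subtree of $y$. Under the planted law these variables are independent copies of $M_r$. By convexity, $|\artanh(\theta z)|\le\beta|z|$ for $|z|\le1$. Hence $m_{r+1}\le\beta d\,m_r^{p-1}\le\beta d\,m_r^2$. Choose $r_0$ with $\beta d\,m_{r_0}\le e^{-1}$. Then $\beta d\,m_r\le\exp(-2^{r-r_0})$ for $r\ge r_0$.
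\end{proof}

For $s\in\{\pm1\}^T$ and $S\subseteq I$, let $s^S$ be obtained by reversing the values of the edges that contain an odd number of vertices of $S$. Put
\[
 Z_+(s)=\sum_{S\subseteq I:\,u\notin S}w(s^S),\qquad
 Z_-(s)=\sum_{S\subseteq I:\,u\in S}w(s^S).
\]
A \emph{query} of $T$ returns each set $S$ with $u\in S\subseteq I$ with probability
\[
 q(S\mid s)=\frac{w(s^S)}{\max\{Z_+(s),Z_-(s)\}}.
\]
Such a set is called a \emph{switch}. With the remaining probability $q(\bot\mid s)$, the query \emph{fails}.

\begin{lemma}\label{lem:switch}
Every switch $S$ satisfies
\begin{equation}\label{eq:balance}
 w(s)\,q(S\mid s)=w(s^S)\,q(S\mid s^S).
\end{equation}
If $s$ has law $w$, the query fails with probability at most $2m(T)$.
\end{lemma}
\begin{proof}
Since $u\in S$, we have $Z_\pm(s^S)=Z_\mp(s)$. Both sides of \eqref{eq:balance} therefore equal $w(s)w(s^S)/\max\{Z_+(s),Z_-(s)\}$. Next,
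\[
 q(\bot\mid s)=\frac{(Z_+-Z_-)_+}{\max\{Z_+,Z_-\}}\le2\,\frac{|Z_+-Z_-|}{Z_++Z_-}.
\]
For $s=s(X)$, the last fraction is $|\E[X_u\mid J,X_{V(T)\setminus I}]|$. Take expectations.
\end{proof}

\subsection{Free interfaces}
Fix disjoint sets $E^-,F\subseteq E$ of old and new edges, and put $E^+=E^-\cup F$. For $b\in E^-$ and $u\in b$, let $I(b,u)$ be the set of vertices at distance less than $r$ from $u$ in $E^+\setminus\{b\}$. Let $T(b,u)$ consist of $u$ and the edges of $E^+\setminus\{b\}$ that meet $I(b,u)$. We call $R(b,u)=\{b\}\cup T(b,u)$ a \emph{region} and $b$ its \emph{stem}. If the region is a hypertree, then $T(b,u)$ is a rooted hypertree as above, with $I=I(b,u)$, and it meets $b$ only in $u$. In that case every edge of $E^+$ meeting a switch of $T(b,u)$ belongs to the region.

The following exploration reads a configuration $x$ and seeds $\omega_u\in[0,1]$, one for each vertex. The answer to a query of $T(b,u)$ is a fixed function of the values $s(x)$ on that tree and of $\omega_u$. It has law $q$ when $\omega_u$ is uniform.

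We maintain a set $U$ of explored edges, partitioned into a \emph{core} $\mathcal C$ and some \emph{armed} regions. Initially $U=\mathcal C=F$. An edge of $E^+\setminus U$ is \emph{pending} if it meets the core. While pending edges exist, take the lexicographically first one, $b$. Let $v$ be its least vertex in $V(\mathcal C)$, let $u$ be the least vertex of $b\setminus\{v\}$, and put $R=R(b,u)$. Perform one of the following steps.
\begin{enumerate}
\item[(Q)] If $R$ is a hypertree and $V(R)\cap V(U)=\{v\}$, query $T(b,u)$. If a switch is returned, arm $R$ and record the switch. If the query fails, add $R$ to the core.
\item[(C)] Otherwise there is a \emph{collision}. Add $R$ to the core, together with every armed region that shares with $R$ a vertex outside $V(\mathcal C)$.
\end{enumerate}
In both cases $U$ becomes $U\cup R$, so the exploration terminates. The connected components of $U$ are called \emph{clusters}.

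\begin{lemma}\label{lem:explore}
The exploration has the following properties.
\begin{enumerate}
\item[(a)] At all times, an armed region shares exactly one vertex with the rest of $U$. This vertex belongs to the core and to the stem, and not to the tree.
\item[(b)] The queried regions lie in $E^-$ and are edge-disjoint. Their trees are vertex-disjoint. At termination, each of them is armed or contained in the core.
\item[(c)] At termination, every edge of $E^+$ meeting the core is a core edge or the stem of an armed region.
\item[(d)] A query leaves $\chi(U)$ unchanged, and a collision decreases it by at least one.
\end{enumerate}
\end{lemma}
\begin{proof}
In (Q), the new region meets $U$ only at a core vertex. In (C), a region that stays armed meets $R$ at most in its own core vertex. Thus (a) is preserved. A queried tree is disjoint from $V(U)$ when it is queried, and $F\subseteq U$, which gives (b). Part (c) follows from (a) and the absence of pending edges.

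For (d), add the edges of $R$ one at a time, starting with $b$ and continuing in breadth-first order from $u$. An edge already in $U$ does not change $\chi$. A new edge with $i\ge1$ vertices already present changes $\chi$ by $1-i$. In (Q) we always have $i=1$. Conversely, suppose that $\chi$ never decreases. Then $b$ meets $U$ only in $v$, so $u\notin V(U)$. Inductively, each later edge contains a vertex that is already present but lies outside the original $V(U)$. That edge is therefore new, and its other vertices are new as well. Hence $R$ is a hypertree meeting $U$ only in $v$, and the step is not a collision.
\end{proof}

\subsection{Edge insertion}
Consider a final cluster whose core edges are linearly independent over $\mathbb F_2$, and an edge $a\in F$ in this cluster. There is a set $D_a^0$ of core vertices of the cluster that has odd intersection with $a$ and even intersection with every other core edge. Choose it by Gaussian elimination with a fixed rule, using only this cluster. Let $D_a$ be the union of $D_a^0$ and the switches of all armed regions whose stems meet $D_a^0$. If the core edges of the cluster are dependent, put $D_a=\varnothing$.

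Given target values $\xi\in\{\pm1\}^F$, define
\[
 \Phi(x,\omega,\xi)=x^D,
\]
where $D$ is the symmetric difference of the sets $D_a$ over all $a\in F$ with $s_a(x)\ne\xi_a$.

\begin{proposition}\label{prop:insertion}
Fix the signs on $E^-$. Let $X\sim\mu_{E^-}$, uniform seeds $\omega$, and $\xi\sim w$ be independent. Let $\delta$ be the probability that the final core edges are linearly dependent, and let $\nu$ be the law of $\Phi(X,\omega,\xi)$. Averaging over uniform signs on $F$, we have
\begin{equation}\label{eq:insertion}
 \E_{J_F}\Bigl|\frac{Z(E^+)}{Z(E^-)}-1\Bigr|\le2\delta,
 \qquad
 \E_{J_F}\|\nu-\mu_{E^+}\|_{\TV}\le2\delta.
\end{equation}
\end{proposition}
\begin{proof}
The exploration does not read the signs on $F$, so $\delta$ does not depend on them. Fix a possible transcript $\tau=(\tau_1,\tau_2,\ldots)$ of answers that ends with independent core edges. It determines the queried trees $T_i$, the core, and the sets $D_a$. No seed is used twice, by Lemma~\ref{lem:explore}(b). Therefore
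\begin{equation}\label{eq:transcript}
 \pi_\tau(x):=\PP(X=x,\tau)\ \propto\ \prod_{c\in E^-}w(s_c(x))\prod_iq(\tau_i\mid s_{T_i}(x)).
\end{equation}

We claim that $\pi_\tau(x^{D_a})=\pi_\tau(x)$. By Lemma~\ref{lem:explore}(a) and (c), flipping $D_a^0$ reverses the value of $a$ and of each armed stem meeting $D_a^0$, and of no other edge of $E^+$. The switch attached to such a stem restores its value and replaces $s_{T_i}$ by $s_{T_i}^{\tau_i}$. It changes nothing else. The queried trees are disjoint and do not contain $a$. Thus the only factors of \eqref{eq:transcript} that are affected group into products $w(s_{T_i})q(\tau_i\mid s_{T_i})$, and these are invariant by \eqref{eq:balance}. This proves the claim.

Flipping $D_a$ reverses the value of $a$ and of no other edge of $F$. Given $\tau$, the output therefore equals $x$ exactly when $\xi=s_F(x)$ and $X$ is one of the $2^{|F|}$ distinct configurations obtained from $x$ by flipping some of the sets $D_a$. By the claim,
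\[
 \PP\bigl(\Phi(X,\omega,\xi)=x,\ \tau\bigr)
 =2^{|F|}w(s_F(x))\,\pi_\tau(x)
 =\pi_\tau(x)\prod_{a\in F}(1+\theta s_a(x)).
\]
Sum over these transcripts and put $\Lambda=Z(E^+)/Z(E^-)$. We find that $\nu$ has a part of mass $1-\delta$ that is bounded pointwise by $\Lambda\mu_{E^+}$. Consequently
\[
 \Lambda\ge1-\delta,\qquad\|\nu-\mu_{E^+}\|_{\TV}\le\delta+(\Lambda-1)_+.
\]
Since $\E_{J_F}\Lambda=1$, we have $\E_{J_F}(\Lambda-1)_+=\E_{J_F}(1-\Lambda)_+\le\delta$. Both bounds follow.
\end{proof}

\section{Stable sampling}\label{sec:stable}

\subsection{Sparse defects}
Give the edges of $H$ independent uniform labels in $\{1,\ldots,K\}$, and let $E_j$ consist of the edges with label at most $j$. At \emph{stage} $j$ we use Section~\ref{sec:local} with $E^-=E_{j-1}$ and $E^+=E_j$. Put
\[
 \rho=9(r+1),\qquad\kappa=13\rho,
\]
and let $L$ be an integer in $[\log n,\log^{3/2}n]$.

A region is \emph{failing} for $(x,\omega)$ if it is a hypertree contained in $E^-$ and its query, if made, would fail. A family of regions is \emph{separated} if the regions are edge-disjoint and their trees are vertex-disjoint. We call $(x,\omega)$ \emph{good} for the stage if the following holds for every integer $k\in[L,\log^{3/2}n]$. Each connected subhypergraph of $E^+$ with at most $\kappa k$ edges meets fewer than $k$ edges of $F$, and fewer than $k$ members of any separated family of failing regions.

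To estimate the probability of this event we use a tree-counting bound familiar from cluster expansions~\cite{KP86}.

\begin{lemma}\label{lem:count}
Consider finitely many pieces $\sigma$, with nonempty vertex sets $V(\sigma)$ and weights $z(\sigma)\ge0$. Suppose that, for some $\lambda>0$,
\begin{equation}\label{eq:kp}
 \sum_{\sigma:\,v\in V(\sigma)}z(\sigma)e^{\lambda|V(\sigma)|}\le\lambda
 \qquad\text{for every }v.
\end{equation}
Then, for every $v$, the sum of $\prod z(\sigma)$ over sets of pieces that cover $v$ and have connected intersection graph is at most $e^\lambda$.
\end{lemma}
\begin{proof}
Include the empty set in the sum, with weight one, and induct on an upper bound for the number of pieces. Remove the pieces containing $v$. The others form smaller, vertex-disjoint connected families. Assign each family to a vertex that it shares with a removed piece. No vertex receives two families. By induction the sum is at most $\prod_{\sigma:\,v\in V(\sigma)}(1+z(\sigma)e^{\lambda|V(\sigma)|})\le e^\lambda$.
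\end{proof}

\begin{lemma}\label{lem:good}
Under nonreconstruction there are $r$ and $K$, depending only on $p,d,\beta$, with the following property. At any stage, draw $(J,X)$ from the planted law on $E^-$ and take independent uniform seeds. Then, averaging also over $H$ and the labels,
\[
 \PP\bigl(\mathcal G\text{ holds and }(X,\omega)\text{ is not good}\bigr)\le8ne^{-L}.
\]
\end{lemma}
\begin{proof}
We first treat failing regions. A violation provides a separated family of $k\ge L$ failing regions and at most $\kappa k$ further edges, outside those regions, such that the whole union is connected. Call this set of regions and edges a \emph{witness}. On $\mathcal G$, each region has at most $\log^2n$ edges by Lemma~\ref{lem:geometry}(b). We may thus restrict attention to witnesses with at most $\log^4n$ edges in total. Given $H$ and the labels, queries in a separated family fail independently, with probabilities at most $2m(T)$.

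Put $\lambda=(2p)^{-2}(1+2pd)^{-r}$. In each ensemble we define pieces, which are edges or regions, and activities $\alpha(\sigma)$ with two properties. First, a given admissible set of pieces is a witness with probability at most $2\prod\alpha(\sigma)$. Second, for every $v$,
\begin{equation}\label{eq:activity}
 \sum_{\text{edges }a\ni v}\alpha(a)\le d,
 \qquad
 \sum_{\text{regions }R:\,v\in V(R)}\alpha(R)e^{\lambda|V(R)|}\le\frac{6d}{\lambda}\sqrt{m_r}.
\end{equation}

In the regular ensemble, condition on $H$ and the labels. The pieces are the edges of $E^+$, with activity one, and the regions that are hypertrees, with activity $2m_r$. Monotonicity gives $m(T)\le m_r$ for each of these regions. At most $d/\lambda$ regions contain $v$, and each has at most $1/\lambda$ vertices. Both properties follow.

In the Erd\H{o}s--R\'enyi ensemble, each $p$-set belongs to $E^-$ independently with probability $\pi_0=d_0/\binom{n-1}{p-1}$, where $d_0\le d$. The pieces are all $p$-sets, with activity $d/\binom{n-1}{p-1}$, and all triples $(b,u,T)$ on $[n]$ that could occur as hypertree regions, with activity
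\[
 \alpha(b,u,T)=2m(T)\,\pi_0^{|T|+1}e^{-d_0|I|}.
\]
In a witness, all listed edges are present, and no other edge of $E^-$ meets the disjoint interiors $I$. If these interiors contain $\iota$ vertices in total, at least $\iota\binom{n-\iota}{p-1}-\log^4n$ further $p$-sets must be absent from $E^-$. This has probability at most $e^{-d_0\iota+o(1)}$, which gives the first property.

For a fixed root and a fixed shape of $T$, the sum of $\pi_0^{|T|}e^{-d_0|I|}$ over labelings is at most
\[
 \frac{(d_0(p-1)!)^{|T|}e^{-d_0|I|}}{|\operatorname{Aut}(T)|}.
\]
This is the probability of that shape in the depth-$r$ hypertree with $\mathrm{Poisson}(d_0)$ child edges. Summing over the stem contributes a factor at most $d$. By symmetry, requiring $v\in V(R)$ in place of a fixed root contributes a factor $|V(R)|$. Now let $\mathcal T$ be the depth-$r$ hypertree with $\mathrm{Poisson}(d)$ child edges, and put $N=|V(\mathcal T)|+p-1$. By monotonicity, the inequality $\lambda N\le e^{\lambda N}$, and Cauchy--Schwarz, the second sum in \eqref{eq:activity} is at most
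\[
 2d\,\E\bigl[Ne^{\lambda N}m(\mathcal T)\bigr]
 \le\frac{2d}{\lambda}\bigl(\E e^{4\lambda N}\bigr)^{1/2}\sqrt{m_r}.
\]
Put $t=4p\lambda$, and let $\phi_i$ be the logarithmic moment generating function at $t$ of the number of vertices of depth at most $i$. Then $\phi_0=t$ and $\phi_{i+1}=t+d(e^{(p-1)\phi_i}-1)$. Since $e^y-1\le2y$ on $[0,1]$, induction gives $\phi_i\le t(1+2pd)^i\le1/p$ for $i\le r$. As $N\le p|V(\mathcal T)|$, we get $\E e^{4\lambda N}\le e$. This proves \eqref{eq:activity}.

In either ensemble, put $\eta=\lambda/(6(d+1))$, and define $z=\eta\alpha$ for edges and $z=e\eta^{-\kappa}\alpha$ for regions. Edges contribute at most $\lambda/2$ to \eqref{eq:kp}. Regions contribute at most
\[
 6ed\,\eta^{-\kappa}\lambda^{-1}\sqrt{m_r}=e^{O(r^2)}\sqrt{m_r}.
\]
By Lemma~\ref{lem:decay}, we can fix $r$ so that this is at most $\lambda/2$. A witness with $k$ regions has at most $\kappa k$ edge pieces, so $\prod\alpha\le e^{-k}\prod z$. Lemma~\ref{lem:count} now bounds the probability of a witness by $2ne^\lambda e^{-L}\le6ne^{-L}$.

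Finally consider the edges of $F$. Condition on $H\in\mathcal G$. By Lemma~\ref{lem:geometry}(a) and (b), the probability that some connected subhypergraph with at most $\kappa k$ edges meets $k$ edges with a given label is at most $e^{C_1\kappa k}2^{C_1\kappa k}K^{-k}$. Fix $K\ge e^{2C_1\kappa+1}$. The sum over $k\ge L$ is then at most $2e^{-L}$.
\end{proof}

\subsection{Disagreement bounds}
From now on $r$ and $K$ are fixed as in Lemma~\ref{lem:good}. In this subsection we assume $\mathcal G$, work at one stage, and measure distances in $E^+$.

Mark one vertex of each edge of $F$. Also mark the vertex $v$ at every failed query and every collision. Marks are counted with multiplicity. The region added in such a step lies within distance $r+1$ of $v$, and any armed region absorbed with it lies within distance $3(r+1)$. Every core vertex is therefore within distance $3(r+1)$ of a mark of its cluster, and every vertex of the cluster is within distance $4(r+1)$ of one.

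This has the following consequence. Let $\Gamma_0$ be connected, and let $Q_1,Q_2,\ldots$ be clusters, possibly from different runs, with $N$ marks in total. Suppose each $Q_i$ is within distance $r+1$ of $\Gamma_0\cup Q_1\cup\dots\cup Q_{i-1}$. The marks can then be joined to $\Gamma_0$ one at a time by paths of length at most $\rho$. Thus they all lie on a connected $\Gamma\supseteq\Gamma_0$ with
\begin{equation}\label{eq:skeleton}
 |\Gamma|\le|\Gamma_0|+\rho N.
\end{equation}
Adding $\rho$ successive layers of incident edges to $\Gamma$ gives a connected subhypergraph $\Gamma^+$ that contains all the $Q_i$. If $|\Gamma|\le\kappa k$ with $L\le k\le\log^{3/2}n$, Lemma~\ref{lem:geometry}(b) and (c) give
\begin{equation}\label{eq:thick}
 |\Gamma^+|\le C_2k,\qquad\ex(\Gamma^+)\le\frac{C_1C_2k}{\log n}<k,
 \qquad C_2:=C_1^\rho\kappa.
\end{equation}

\begin{lemma}\label{lem:clusters}
Run the exploration on a good pair $(x,\omega)$.
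\begin{enumerate}
\item[(a)] Let $k\in[L,\log^{3/2}n]$ be an integer, and consider some of the clusters present at one moment. If their marks all lie on a connected $\Gamma$ with $|\Gamma|\le\kappa k$, then they have fewer than $4k$ marks in total.
\item[(b)] Every cluster has at most $4L$ marks, and the final core edges are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The failed queries form a separated family by Lemma~\ref{lem:explore}(b). Since the pair is good, these clusters contain fewer than $k$ edges of $F$ and fewer than $k$ failed queries. Follow $\chi$ on the part of $U$ that ends up in these clusters. Initially it is at most the number of their edges in $F$, hence less than $k$. At the given moment it is at least $-\ex(\Gamma^+)>-k$, by \eqref{eq:thick}. Lemma~\ref{lem:explore}(d) shows that there were fewer than $2k$ collisions.

(b) Initially each cluster has fewer than $L$ edges, because a good pair admits no connected set of $L$ edges of $F$. Suppose all clusters have at most $4L$ marks before some step. The step merges the clusters that meet $R$ and creates at most one mark. If those clusters had at least $4L$ marks in total, some of them would have between $4L$ and $8L$ marks in total. Each is within distance $r+1$ of $v$. Applying \eqref{eq:skeleton} with $\Gamma_0=\{v\}$ would contradict (a) with $k=L$. The merged cluster therefore has at most $4L$ marks.

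By \eqref{eq:skeleton} and \eqref{eq:thick}, every final cluster has at most $C_2L\le\log^2n$ edges. These edges are independent by Lemma~\ref{lem:geometry}(d), and distinct clusters are vertex-disjoint.
\end{proof}

We regard the target value $\xi_a$ as located at the least vertex of $a$.

\begin{proposition}\label{prop:disagreement}
Let $k\in[L,\log^{3/2}n]$ be an integer, and let $\Gamma_0$ be a connected subhypergraph of $E^+$ with $|\Gamma_0|\le k$. Suppose that $(x,\omega,\xi)$ and $(\tilde x,\tilde\omega,\tilde\xi)$ agree outside $V(\Gamma_0)$, and that $(x,\omega)$ and $(\tilde x,\tilde\omega)$ are good. Then the two values of $\Phi$ agree outside $V(\Gamma_1)$, for a connected subhypergraph $\Gamma_1\supseteq\Gamma_0$ of $E^+$ with $|\Gamma_1|\le C_2k$.
\end{proposition}
\begin{proof}
Let $U$ and $\tilde U$ be the two final explored sets, and let $\Gamma_1$ be the component of $\Gamma_0\cup U\cup\tilde U$ containing $\Gamma_0$. Build $\Gamma_1$ from $\Gamma_0$ by adding final clusters of either run one at a time, each meeting the current union. Suppose that the added clusters from one run ever have at least $4k$ marks. At the first such moment, the total number of marks is at most $4k+4L+4k\le12k$, by Lemma~\ref{lem:clusters}(b). By \eqref{eq:skeleton}, they lie on a connected subhypergraph with at most $k+12\rho k\le\kappa k$ edges. This contradicts Lemma~\ref{lem:clusters}(a). Hence $\Gamma_1$ has at most $8k$ marks, and \eqref{eq:skeleton} and \eqref{eq:thick} give $|\Gamma_1|\le C_2k$.

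Put $W=[n]\setminus V(\Gamma_1)$. Every region used in either run is connected and belongs to the explored set of that run. It therefore lies inside $W$ or is disjoint from $W$. The same is true of every edge that is ever pending. Steps outside $W$ do not alter the state inside $W$. A step inside $W$ treats the first pending edge in $W$, and its outcome depends only on the state and the input inside $W$. By induction, the two runs perform the same sequence of steps inside $W$. They have the same clusters there, with the same cores and switches, and thus the same sets $D_a$. Each $D_a$ lies in the cluster of $a$, so the outputs agree on $W$.
\end{proof}

\subsection{Composition of the stages}

\begin{proposition}\label{prop:sampler}
Assume nonreconstruction and fix $A>0$. There is $C$ such that, with probability $1-o(1)$ over $(H,J)$, there exist independent variables $Y=(Y_1,\ldots,Y_n)$, a map $\Psi$ into $\{\pm1\}^n$, and a set $\mathcal Y$ of inputs with the following properties.
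\begin{enumerate}
\item[(a)] The law of $\Psi(Y)$ is within $n^{-A}$ of $\mu$ in total variation, and $\PP(Y\notin\mathcal Y)\le n^{-A}$.
\item[(b)] If $y,y'\in\mathcal Y$ differ in one coordinate, then $\Psi(y)$ and $\Psi(y')$ agree outside the vertex set of a connected subhypergraph with at most $C\log n$ edges.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $L=\lceil(A+3)\log n\rceil$. Let $X_0$ be uniform, and put $X_j=\Phi(X_{j-1},\omega^j,\xi^j)$ at stage $j$, with fresh independent seeds and target values. The variable $Y_v$ consists of $X_0(v)$ and all seeds and target values located at $v$. Set $\Psi(Y)=X_K$, and let $\mathcal Y$ be the event that $(X_{j-1},\omega^j)$ is good at every stage $j$.

On $\mathcal G$, part (b) follows by applying Proposition~\ref{prop:disagreement} $K$ times, starting from a single vertex. The final subhypergraph has at most $C_2^KL=O(\log n)$ edges.

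For (a), let $\gamma_j$ be the planted probability, given $H$ and the labels, that the pair at stage $j$ is not good. Put $\gamma=\sum_j\gamma_j$. By Lemma~\ref{lem:good} and Markov's inequality, with probability $1-o(1)$ the event $\mathcal G$ holds and $\gamma\le n^{-A-1}$. Fix such $H$ and labels. Expectations below are over uniform signs.

Let $g_j(J)$ be the probability that $(X,\omega)$ is not good at stage $j$ when $X\sim\mu_{E_{j-1}}$. Let $e_j(J)$ be the total variation distance between $\mu_{E_j}$ and the output of stage $j$ on this input. The description of the planted law gives $\E[Z(E_{j-1})g_j]=\gamma_j$. By Lemma~\ref{lem:clusters}(b), Proposition~\ref{prop:insertion} applies with $\delta\le g_j$. Therefore
\[
 \E|Z(E_j)-Z(E_{j-1})|\le2\gamma_j,\qquad\E e_j\le2\E g_j.
\]
Since $Z(E_0)=1$, we obtain $\E|Z(E_j)-1|\le2\gamma$ for every $j$. It follows that $\E g_j\le\gamma_j+2\gamma\le3\gamma$ and $\E e_j\le6\gamma$.

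For fixed signs, the law of $X_j$ is within $\sum_{i\le j}e_i$ of $\mu_{E_j}$. Hence both quantities in (a) are at most $\sum_jg_j+K\sum_je_j$. This has expectation $O(n^{-A-1})$, and Markov's inequality completes the proof.
\end{proof}

\section{Mixing bounds}
We first prove \eqref{eq:wpi}. Apply Proposition~\ref{prop:sampler} with $A+2$ in place of $A$, and assume $\mathcal G$. Put $\delta=n^{-A-2}$, let $\nu$ be the law of $\Psi(Y)$, and let $Y^{(v)}$ be obtained by resampling $Y_v$. Since $\|f\|\le1$, the Efron--Stein inequality gives
\[
 \Var_\mu(f)\le4\delta+\Var_\nu(f)
 \le4\delta+\frac12\sum_v\E\bigl\|f(\Psi(Y))-f(\Psi(Y^{(v)}))\bigr\|^2.
\]
The set $\{x:\nu(x)>2\mu(x)\}$ has $\nu$-measure at most $2\delta$. Discard the event that $\Psi(Y)$ belongs to this set, or that $Y$ or $Y^{(v)}$ lies outside $\mathcal Y$. This costs at most $8n\delta$ in total. Let $\ell=O(\log n)$ be an integer that is at least $\log n$ and at least the bound in Proposition~\ref{prop:sampler}(b). Let $\mathcal S$ be the family of all subsets of vertex sets of connected subhypergraphs with at most $\ell$ edges. Then
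\begin{equation}\label{eq:flip-sum}
 \Var_\mu(f)\le12n\delta+n\sum_{D\in\mathcal S}\sum_x\mu(x)\|f(x)-f(x^D)\|^2.
\end{equation}
Lemma~\ref{lem:geometry}(a) gives $|\mathcal S|\le e^{C_1\ell}2^{p\ell}$.

For $D\in\mathcal S$, flip its at most $p\ell$ spins in a fixed order. At most $C_1\ell$ edges meet $D$, so every configuration $y$ on the path from $x$ to $x^D$ satisfies $\mu(x)\le e^{2\beta C_1\ell}\mu(y)$. Moreover,
\[
 \sum_y\min\{\mu(y),\mu(y^{\{v\}})\}\,\|f(y)-f(y^{\{v\}})\|^2\le4\mu[\Var_v(f)].
\]
By Cauchy--Schwarz, the inner sum in \eqref{eq:flip-sum} is at most $4p\ell e^{2\beta C_1\ell}\mathcal D(f)$. All these factors are polynomial in $n$, and $12n\delta\le n^{-A}$. This proves \eqref{eq:wpi}.

To prove \eqref{eq:mix}, write $P=n^{-1}\sum_vP_v$, where $P_v$ resamples the spin at $v$, and put $\Ent(h)=\mu[h\log h]-\mu[h]\log\mu[h]$. Let $\Ent_v$ be the corresponding entropy conditional on all spins except $x_v$. Convexity, the chain rule, and the inequality $\Ent(h)\ge\Var(\sqrt h)$ give
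\begin{equation}\label{eq:dissipation}
 \Ent(h)-\Ent(Ph)\ge\frac1n\sum_v\mu[\Ent_v(h)]\ge\frac1n\mathcal D(\sqrt h)
 \qquad(h\ge0).
\end{equation}
Let $h_{t,y}(x)=P^t(y,x)/\mu(x)$. By reversibility, $h_{t+1,y}=Ph_{t,y}$. Also $\sum_y\mu(y)\Ent(h_{0,y})\le n\log2$. Summing \eqref{eq:dissipation} shows that, for every integer $t_*\ge1$, some $t<t_*$ satisfies
\[
 \sum_y\mu(y)\mathcal D\bigl(\sqrt{h_{t,y}}\bigr)\le n^2/t_*.
\]
For this $t$, consider the unit vectors
\[
 f(x)=\bigl(\sqrt{P^t(x,y)}\bigr)_y=\bigl(\sqrt{\mu(y)h_{t,y}(x)}\bigr)_y.
\]
They satisfy $\mathcal D(f)\le n^2/t_*$. Apply \eqref{eq:wpi} with $4A+1$ in place of $A$, and call its exponent $C'$. For $t_*=\lceil n^{C'+4A+3}\rceil$ we get $\Var_\mu(f)\le2n^{-4A-1}$. By Cauchy--Schwarz, $\|P^t(x,\cdot)-P^t(x',\cdot)\|_{\TV}\le\|f(x)-f(x')\|$. Averaging over independent $x,x'\sim\mu$ yields
\[
 \sum_x\mu(x)\|P^t(x,\cdot)-\mu\|_{\TV}\le\sqrt{2\Var_\mu(f)}\le n^{-2A}.
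\]
Markov's inequality provides $\Omega_*$. The distance to stationarity is nonincreasing in time, so \eqref{eq:mix} follows. This completes the proof of Theorem~\ref{thm:main}.

\paragraph{Producing an initial state.}
On $\mathcal G$, every region has $O(\log n)$ vertices, so a query can be answered by enumerating the subsets of its interior. Each exploration takes at most $|E|$ steps, and the sets $D_a$ come from Gaussian elimination. With unit-cost real arithmetic and uniform random seeds, $\Psi(Y)$ is therefore computable in polynomial time. Its law is within $n^{-A}$ of $\mu$, and it lies in $\Omega_*$ with probability at least $1-2n^{-A}$.

The assumption $p\ge3$ enters twice. It makes the reconstruction recursion quadratic at zero, and it makes small sets of edges linearly independent. For two-body interactions the recursion has a linear term, and switches fail too often for this argument.

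Our exponent $C$ grows quickly with the number of stages, and we expect the true mixing time from typical states to be $n^{1+o(1)}$. Convergence from a uniformly random initial state is a further question that the present argument does not address.

\end{document}
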